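\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{cite}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\bT}{\overline{T}}
\newcommand{\bt}{\bar t}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\finproof}{{\hfill \rule{5pt}{5pt}}\medskip}

\begin{document}

\begin{center}
{\Large \textsf{Gaussian operator growth for closed and open\\[1.2ex]
integrable spin chains}}

\vspace{6mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In a spin chain with nearest neighbour interactions, the $n$-fold commutator
of the Hamiltonian with a local operator can be as large as $(Cn/\log n)^n$.
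Numerical work suggests a much slower growth for integrable chains. We prove
the bound $(C\sqrt n)^n$, in operator norm and uniformly in the length, for
every chain built on a regular $R$ matrix with generically invertible partial
transpose. This covers the closed $gl(N)$ chains in any representation, the
XXZ, XYZ and Hubbard chains, and open chains with integrable boundaries. For
Hermitian Hamiltonians, local spectral functions therefore have Gaussian
tails in every stationary state.\\
The exponent $1/2$ is optimal. For the Heisenberg, XXZ and fundamental
$gl(N)$ chains at infinite temperature, the Lanczos coefficients of a
transverse spin obey $b_n\le C\sqrt n$ and $(b_1\cdots b_n)^{1/n}\ge c\sqrt n$.
\end{abstract}

\noindent MSC: 82B23, 81R12, 82C10

\section{Introduction}

The quantitative study of operator growth in spin chains goes back to
H.~Araki \cite{araki}. Let $H$ be a nearest neighbour Hamiltonian,
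$\delta=[H,\,\cdot\,]$, and $O$ a local operator. Araki showed that
$e^{\tau H}Oe^{-\tau H}$ remains entire in $\tau$ on the infinite chain. The
general estimates read \cite{araki,bouch,avdy}
\begin{equation}\label{generic}
\|\delta^nO\|\le \Big(\frac{Cn}{\log n}\Big)^n\quad(n\ge2),\qquad
\|e^{\tau H}Oe^{-\tau H}\|\le \exp\big(Ce^{C|\tau|}\big).
\end{equation}
According to the universal operator growth hypothesis \cite{parker}, generic
chains saturate them, and this has been established for the Ising chain in a
tilted field \cite{cao}. At the other extreme, the transverse spin
autocorrelation of the free XX chain at infinite temperature is a Gaussian
\cite{brja,cape}, which corresponds to a growth $(C\sqrt n)^n$.

Several problems depend on this growth. It governs the high frequency tail of
dynamical correlations, hence the absorption of energy from a fast drive
\cite{adh}, and the energy that a local operation can transfer \cite{akl}. It
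also controls the Lanczos coefficients $b_n$, which are the input of the
recursion method \cite{vimu} and define the Krylov complexity \cite{parker}.

For interacting integrable chains the evidence is numerical. Many moments of
the Heisenberg and XXZ chains have been computed exactly \cite{rmp,bvsm}. A
law $b_n\sim\sqrt n$ was observed in \cite{parker}, and a nearly Gaussian
decay of matrix elements with the energy difference in \cite{lmvr}. To our
knowledge, no bound better than (\ref{generic}) has been proved, even for the
Heisenberg chain. We settle this question:
\begin{itemize}
\item[-] For closed chains defined by an admissible $R$ matrix,
$\|\delta^nO\|\le(C\sqrt n)^n$ and
$\|e^{\tau H}Oe^{-\tau H}\|\le Ce^{C|\tau|^2}$ (theorem \ref{th:closed}).
This includes the $gl(N)$ chains in an arbitrary representation.
\item[-] For the XXZ and fundamental $gl(N)$ chains the exponent is exact,
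and $b_n\le C\sqrt n$ for all $n$ (theorem \ref{th:lanczos}).
\item[-] The upper bounds persist on open chains with integrable boundaries,
wherever the operator is located (theorem \ref{th:open}).
\end{itemize}

The method has points in common with the treatment of the analytical Bethe Ansatz by
Arnaudon, Cramp\'e, Doikou, Frappat and Ragoucy \cite{acdfr}. These authors
work with the monodromy matrix and its inverse at the level of the exchange
algebra, whose relations do not depend on the quantum spaces. They then
determine eigenvalues from analyticity and from a fusion relation which
isolates the quantum determinant. We use exchange relations and an analogue of
this fusion relation to bound operator norms.
Reordering $K$ monodromy matrices and their inverses takes $O(K^2)$
exchanges, each at a cost independent of the length of the chain, and this is
the origin of the Gaussian. Two other classical ideas are used: the inversion
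relation for transfer matrices \cite{strog}, and the approximation of
$e^{\tau H}$ by a product of transfer matrices with adjusted spectral
parameters \cite{klsa}.

Section \ref{sect:closed} treats closed chains and section \ref{sect:open}
open ones. Each of them sets up the algebra, proves the bound and then turns
to examples.

\section{Closed spin chain\label{sect:closed}}

\subsection{The $R$ matrix}

Let $V$ be a Hermitian space of dimension $d$. We write $E_{ij}$ for the
matrix units, $\cP$ for the permutation of $V\otimes V$ and $\|\cdot\|$ for
the operator norm. The partial transpose of
$R=\sum R_{ik,jl}\,E_{ij}\otimes E_{kl}$ has the entries
$R^{\,t}_{il,jk}=R_{ik,jl}$.

\begin{definition}
A function $R(u,v)\in\End(V\otimes V)$, holomorphic near $(0,0)$, is called
admissible if it has the following properties.\\[1mm]
(i) Yang--Baxter equation:
\begin{equation}\label{ybe}
R_{12}(u,v)R_{13}(u,w)R_{23}(v,w)=R_{23}(v,w)R_{13}(u,w)R_{12}(u,v).
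\end{equation}
(ii) Regularity: $R(0,0)=\cP$.\\[1mm]
(iii) Non-degeneracy: $D(u,v)=\det R^{\,t}(u,v)$ is not identically zero.
\end{definition}
Property (iii) is a weak form of crossing unitarity. We fix an admissible
$R$ and set
\begin{equation}\label{ham}
h=\cP\,\partial_uR(u,0)\big|_{u=0},\qquad
H=\sum_{x=1}^{L}h_{x,x+1},\qquad \delta=[H,\,\cdot\,],
\end{equation}
where $L\ge2$ and the site $L+1$ is the site $1$. We do not assume that $h$
is Hermitian. Until section \ref{sect:ex}, all constants depend on $R$ only.

We choose $r_0>0$ such that $R$ is holomorphic and invertible near the closed
bidisc $|u|,|v|\le r_0$. By regularity we may also require that, for
$|u|\le r_0$, $X\in\End(V)$ and both signs,
\begin{equation}\label{small}
R(u,0)^{\pm1}(X\otimes1)R(u,0)^{\mp1}=1\otimes X+\sum_{i,j}E_{ij}\otimes Z_{ij},
\qquad \sum_{i,j}\|Z_{ij}\|\le\tfrac12\|X\|.
\end{equation}

\subsection{Monodromy matrix and exchange relations}

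For a segment of $\ell\ge0$ sites and an auxiliary space $a\simeq V$, let
\begin{equation}
T_a(u)=R_{a\ell}(u,0)\cdots R_{a1}(u,0),\qquad \bT_a(u)=T_a(u)^{-1}.
\end{equation}
The entries $T_{ij}(u)$ and $\bT_{ij}(u)$ are operators on the segment.
Equation (\ref{ybe}) gives $R\,T_a(u)T_b(v)=T_b(v)T_a(u)R$ with
$R=R_{ab}(u,v)$. Hence
\begin{equation}\label{exch1}
T_a(u)T_b(v)=R^{-1}\,T_b(v)T_a(u)\,R,\qquad
\bT_b(v)\bT_a(u)=R^{-1}\,\bT_a(u)\bT_b(v)\,R,
\end{equation}
and also $\bT_b(v)R\,T_a(u)=T_a(u)R\,\bT_b(v)$. Introduce the
$d^2\times d^2$ matrices with operator entries
$$
{\cal X}_{j'k',jk}=\bT_{kk'}(v)\,T_{j'j}(u),\qquad
{\cal Y}_{il,i'l'}=T_{ii'}(u)\,\bT_{l'l}(v).
$$
In components, the last relation reads
\begin{equation}\label{exch2}
R^{\,t}(u,v)\,{\cal X}={\cal Y}\,R^{\,t}(u,v).
\end{equation}

We call a \emph{letter} with argument $u$ any entry of $T(u)$ or $\bT(u)$.
By (\ref{exch1}), (\ref{exch2}) and Cramer's rule, a product of two letters
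with arguments $u$ and $v$ is a linear combination of products in the
opposite order. The argument and the type ($T$ or $\bT$) of each letter are
preserved, and only the indices change. For $|u|,|v|\le r_0$, the absolute
values of the coefficients add up to at most
\begin{equation}\label{cost}
\kappa(u,v)=\frac{c_0}{|D(u,v)D(v,u)|},
\end{equation}
where $c_0$ is taken large enough that $\kappa\ge1$. These coefficients do
not depend on $\ell$.

\subsection{Balanced monomials}

A single letter may have a norm exponentially large in $\ell$. This growth
cancels when $T$ and $\bT$ occur with the same arguments.

\begin{lemma}\label{lem:pair}
For $|u|\le r_0$, all $\ell$ and all indices,
$\|T_{ij}(u)\bT_{kl}(u)\|\le2$ and $\|\bT_{ij}(u)T_{kl}(u)\|\le2$.
\end{lemma}
\textbf{Proof:} The first product is the $(i,l)$ entry of $TE_{jk}T^{-1}$.
Let $N_\ell$ be the supremum of $\|TX_aT^{-1}\|$ over $\|X\|\le1$. Apply
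(\ref{small}) to the innermost conjugation, which is by $R_{a1}$. The other
factors commute with operators on the site $1$, so
$N_\ell\le1+\frac12N_{\ell-1}$. Since $N_0=1$, we get $N_\ell\le2$. The
second product is an entry of $T^{-1}E_{jk}T$, and the same argument applies,
starting from the site $\ell$.
\finproof

\begin{definition}
A balanced monomial of order $K$ is a product, in any order, of one entry of
each of the $2K$ matrices $T(w_1),\bT(w_1),\dots,T(w_K),\bT(w_K)$. The
arguments $w_i$ need not be distinct.
\end{definition}

\begin{proposition}\label{prop:bal}
There is a constant $A_0$ such that, for every $\ell$, every balanced
monomial of order $K$ with $|w_i|\le r_0/2$ has norm at most $e^{A_0K^2}$.
\end{proposition}
\textbf{Proof:} Fix the order of the letters and their indices. The monomial
is then a holomorphic function $F(w_1,\dots,w_K)$ near the closed polydisc of
radius $r_0$.

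Suppose first that $\kappa(w_i,w_j)<\infty$ for all $i<j$. Sort the letters
according to the label $i$ of their argument, by exchanging neighbours and
never exchanging two letters with the same label. Each pair of labels $i<j$
requires at most four exchanges. A sorted monomial is a product of $K$
factors covered by lemma \ref{lem:pair}. Therefore
\begin{equation}\label{sorted}
\log\|F(w)\|\le K\log2+4\sum_{i<j}\log\kappa(w_i,w_j).
\end{equation}

The right hand side is singular at coinciding arguments, but $F$ is not. The
function $D(u,v)D(v,u)$ is holomorphic and not identically zero, so the
logarithm of its modulus is integrable on the torus $|u|=|v|=r_0$. Thus the
non-negative function $\log\kappa$ has a finite mean $\bar\kappa$ there, and
(\ref{sorted}) holds almost everywhere on the torus $|w_1|=\dots=|w_K|=r_0$.

Now $\log\|F\|$ is subharmonic in each variable. Its value at an interior
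point is therefore at most its average over that torus against the product of
the Poisson kernels. For $|w_i|\le r_0/2$, each kernel has mean $1$ and is
bounded by $3$. Every term $\log\kappa(w_i,w_j)$ involves only two variables,
so its average is at most $9\bar\kappa$. We obtain
$\log\|F(w)\|\le K\log2+18\bar\kappa K^2$.
\finproof

\subsection{Transfer matrix and inversion}

On the whole chain, define $t(u)=\tr_aT_a(u)$ and $\bt(u)=\tr_a\bT_a(u)$.
Taking traces in (\ref{exch1}) shows that $[t(u),t(v)]=[\bt(u),\bt(v)]=0$.
When $D(u,v)\ne0$, relation (\ref{exch2}) gives $\tr{\cal X}=\tr{\cal Y}$,
that is $[t(u),\bt(v)]=0$. By continuity this holds for all $u,v$.

By regularity, $t(0)$ is the unitary cyclic shift and $\bt(0)=t(0)^{-1}$. The
usual computation of the first derivative gives $t(0)^{-1}t'(0)=H$.

\begin{proposition}\label{prop:transfer}
There is a constant $A$ with the following property. Let $O$ act on $p\ge1$
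consecutive sites, and let $|u|,|u_1|,\dots,|u_K|\le r_0/2$. Then, for all $L$,
\begin{eqnarray}
\|t(u_1)\cdots t(u_K)\,O\,\bt(u_1)\cdots\bt(u_K)\|&\le&e^{A(K^2+pK)}\,\|O\|,
\label{sandwich}\\
\|\bt(u)\,t'(u)\|&\le&AL.\label{deriv}
\end{eqnarray}
\end{proposition}
\textbf{Proof:} By translation invariance we may assume that $O$ acts on the
sites $1,\dots,p$. Write $T=T^{\rm out}T^{\rm in}$, where $T^{\rm in}$ is the
monodromy matrix of these sites. Then
$$
t(u)=\sum_{i,j}T^{\rm out}_{ij}(u)\,T^{\rm in}_{ji}(u),\qquad
\bt(u)=\sum_{i,j}\bT^{\rm out}_{ij}(u)\,\bT^{\rm in}_{ji}(u).
$$
The operator in (\ref{sandwich}) becomes a sum of $d^{4K}$ tensor products.
In each of them, the outer factor is a balanced monomial of order $K$. The
inner factor has norm at most $c_1^{2pK}\|O\|$, where $c_1$ bounds
$\|R(u,0)^{\pm1}\|$. Proposition \ref{prop:bal} gives (\ref{sandwich}).

The derivative $t'(u)$ is a sum of $L$ terms, the $x$-th one having the
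derivative on $R_{ax}$. In the product of this term with $\bt(u)$, cut both
monodromy matrices on each side of $x$. This gives $d^6$ tensor products of a
bounded operator on the site $x$ with two balanced monomials of order $1$,
and (\ref{deriv}) follows.
\finproof

\begin{proposition}\label{prop:inv}
There are constants $0<r<r_0/2$ and $A_1$ such that, for $|u|\le r$ and all
$L$, the operator $Z(u)=t(u)\bt(u)$ obeys $\|Z(u)^{-1}\|\le2$, and
\begin{equation}\label{log}
t(u)=t(0)\exp\Big(\sum_{k\ge1}\Lambda_ku^k\Big),\qquad
\Lambda_1=H,\qquad \|\Lambda_k\|\le A_1L\,r^{-k}.
\end{equation}
The operators $\Lambda_k$ commute with each other and with $t(0)$.
\end{proposition}
\textbf{Proof:} By (\ref{sandwich}) with $K=p=1$ and $O=1$, we have
$\|Z(u)\|\le e^{2A}$ for $|u|\le r_0/2$. Since $Z(0)=1$, the Schwarz lemma
gives $\|Z(u)-1\|\le\frac12$ for $|u|\le2r$, with some $r<r_0/4$ independent
of $L$. On that disc $t(u)$ is invertible, with
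$t(u)^{-1}=\bt(u)Z(u)^{-1}$, and (\ref{deriv}) gives
$\|t(u)^{-1}t'(u)\|\le2AL$.

Set $\Lambda(u)=\int_0^ut(v)^{-1}t'(v)\,dv$. All the operators involved
commute, so $t(u)=t(0)e^{\Lambda(u)}$. The bound on the Taylor coefficients
of $\Lambda$ is Cauchy's inequality.
\finproof

\noindent\textbf{Remark.} For the fundamental $gl(N)$ chain, $\bT$ is the
quantum comatrix divided by the quantum determinant. The estimate on $Z(u)$
then expresses that, near the regular point, the quantum determinant
dominates the fusion of $t$ with $\bt$. It plays here the part of the fusion
relation of \cite{acdfr}.

\subsection{Growth of local operators}

It remains to write $e^{\tau H}$ with only $O(|\tau|+\log L)$ transfer
matrices. We use the zeros of the truncated exponential series.

\begin{lemma}\label{lem:zeros}
For every $K\ge1$ there exist $z_1,\dots,z_K\in\CC$ with $|z_j|\le8/K$,
$\sum_jz_j=1$, and $\sum_jz_j^k=0$ for $2\le k\le K$.
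\end{lemma}
\textbf{Proof:} Define the $z_j$ by
$\prod_j(1-z_jy)=\sum_{k=0}^K(-y)^k/k!$. The logarithm of this polynomial is
$-y+O(y^{K+1})$, which gives the power sums. For $|y|\le K/8$, the polynomial
differs from $e^{-y}$ by at most
$$
\sum_{k>K}\frac{(K/8)^k}{k!}\le(e/8)^K<e^{-K/8}\le|e^{-y}|.
$$
It has therefore no zero in this disc.
\finproof

\begin{theorem}\label{th:closed}
Let $R$ be admissible. There is a constant $C$ such that, for every $L$,
every operator $O$ acting on $p\ge1$ consecutive sites, every $n\ge1$ and
every $\tau\in\CC$,
\begin{eqnarray}
\|\delta^nO\|&\le&e^{Cp^2}\,(C\sqrt n)^n\,\|O\|,\label{main1}\\
\|e^{\tau H}Oe^{-\tau H}\|&\le&e^{C(p^2+|\tau|^2)}\,\|O\|.\label{main2}
\end{eqnarray}
The same bounds hold for $\delta^nO$ and $e^{\tau\delta}O$ on the infinite
chain.
\end{theorem}
\textbf{Proof:} Each commutator enlarges the support by at most one site on
each side. To prove (\ref{main1}), on a finite or infinite chain, we may
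therefore assume that $L\le p+2n+2$.

Let $|\tau|=\sqrt n$, and let $K$ be the smallest integer such that
$K\ge16\sqrt n/r$ and $2^K\ge L$. Then $K\le A_2(\sqrt n+p)$ for a constant
$A_2$. Put $u_j=\tau z_j$, with the $z_j$ of lemma \ref{lem:zeros}, so that
$|u_j|\le r/2$. By (\ref{log}),
$$
{\bf t}:=t(u_1)\cdots t(u_K)=t(0)^K\,e^{\tau H+{\cal E}},\qquad
{\cal E}=\sum_{k>K}\Lambda_k\sum_{j=1}^Ku_j^k,
$$
and $\|{\cal E}\|\le A_1LK\,2^{-K}\le A_1K$. The operators $t(0)$, $H$ and
${\cal E}$ commute, and $t(0)$ is unitary. Hence
$$
\|e^{\tau H}Oe^{-\tau H}\|\le e^{2A_1K}\,\|{\bf t}\,O\,{\bf t}^{-1}\|.
$$
We also have
${\bf t}^{-1}=\bt(u_1)\cdots\bt(u_K)\prod_jZ(u_j)^{-1}$. Propositions
\ref{prop:transfer} and \ref{prop:inv} now give
$$
\|e^{\tau H}Oe^{-\tau H}\|\le e^{2A_1K}\,2^K\,e^{A(K^2+pK)}\,\|O\|
\le e^{A_3(n+p^2)}\,\|O\|
$$
on the whole circle $|\tau|=\sqrt n$. Since $\delta^nO/n!$ is the $n$-th
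Taylor coefficient of $e^{\tau H}Oe^{-\tau H}$, Cauchy's inequality yields
$$
\|\delta^nO\|\le n!\,n^{-n/2}\,e^{A_3(n+p^2)}\,\|O\|.
$$
With $n!\le n^n$, this is (\ref{main1}).

Finally, for arbitrary $L$ and $\tau$, we sum the exponential series using
(\ref{main1}). We have $n^{n/2}\le e^{n/2}\sqrt{n!}$ and, by the
Cauchy--Schwarz inequality, $\sum_nx^n/\sqrt{n!}\le\sqrt2\,e^{x^2}$ for
$x\ge0$. This gives (\ref{main2}) after enlarging $C$.
\finproof

\begin{corollary}\label{cor:tail}
Assume that $h$ is Hermitian, and let $W\ge0$.\\
(i) If $\Pi_{\le E}$ and $\Pi_{\ge E}$ are the spectral projectors of $H$,
then for all $E$ and $L$
$$
\|\Pi_{\ge E+W}\,O\,\Pi_{\le E}\|\le e^{Cp^2-W^2/4C}\,\|O\|.
$$
(ii) Let $\varphi$ be any stationary state of the finite or infinite chain,
and define the measure $\mu$ by
$\varphi(O^*e^{is\delta}O)=\int e^{is\omega}d\mu(\omega)$. Then
$$
\mu\{|\omega|\ge W\}\le2\,e^{Cp^2-W^2/4C}\,\|O\|^2.
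$$
\end{corollary}
\textbf{Proof:} For $\tau\ge0$, the norm in (i) is at most
$e^{-\tau W}\|e^{\tau H}Oe^{-\tau H}\|$. In (ii), the Fourier transform of
$\mu$ is entire, so that
$\int e^{\pm\tau\omega}d\mu=\varphi(O^*e^{\pm\tau\delta}O)$. In both cases,
use (\ref{main2}) with $\tau=W/2C$.
\finproof

The decay rate does not depend on the operator or on the state. For a general
chain, (\ref{generic}) only gives a decay of the form $e^{-cW\log W}$.

\subsection{Examples\label{sect:ex}}

\subsubsection{$gl(N)$ chains in any representation}

Let $V$ be an irreducible tensor product of finite-dimensional evaluation
modules of the Yangian of $gl(N)$. With one factor, $V$ is an arbitrary
irreducible representation of $gl(N)$. With several factors, $V$ is the unit
cell of a periodic chain, for instance an alternating one. We use two known
facts.
\begin{itemize}
\item[-] A tensor product of evaluation modules is irreducible if and only if
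all pairwise products are, and the product of two equal factors is
irreducible \cite{molev,nata} (see also \cite[theorem 2.4]{acdfr}).
Consequently $V\otimes V$ is irreducible.
\item[-] There is a rational function $R(u)$, with $R(\infty)=1$, such that
$R(u-v)$ solves (\ref{ybe}) and $\cP R(u)$ intertwines $V(u)\otimes V$ with
$V\otimes V(u)$. It fixes the product of the highest weight vectors
\cite{drinfeld}. Here $V(u)$ is the shifted module.
\end{itemize}
The leading Laurent coefficient of $\cP R(u)$ at $u=0$ is a non-zero
endomorphism of the irreducible module $V\otimes V$, hence a non-zero scalar.
Acting on the highest weight vector shows that it occurs at order $u^0$ and
equals $1$. Thus $R(0)=\cP$. Moreover $\det R^{\,t}(u)\to1$ at infinity. So
$R(u-v)$ is admissible, and theorem \ref{th:closed} applies.

The fundamental representation gives $h=\cP$ up to a normalisation and an
additive constant, and for $N=2$ this is the Heisenberg chain. The other
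representations of $gl(2)$ give the integrable chains of higher spin.

\subsubsection{XXZ and XYZ chains}

Consider the eight-vertex solution \cite{baxter} with weights
${\sf a},{\sf b},{\sf c},{\sf d}$, normalised so that ${\sf a}={\sf c}=1$ and
${\sf b}={\sf d}=0$ at $u=0$. It gives
$h=\sum_\alpha J_\alpha\,\sigma^\alpha\otimes\sigma^\alpha$ up to a constant,
and
$$
\det R^{\,t}(u)=({\sf a}^2-{\sf c}^2)({\sf b}^2-{\sf d}^2)
=16J_xJ_yJ_z\,u^3+O(u^4).
$$
It is therefore admissible when $J_xJ_yJ_z\ne0$.

The XXZ chain
\begin{equation}\label{xxz}
h=\sigma^+\otimes\sigma^-+\sigma^-\otimes\sigma^+
+\frac\Delta2\,\sigma^z\otimes\sigma^z
\end{equation}
with $\Delta=\cos\gamma$ comes, after a rescaling of $u$, from
${\sf a}=\sin(u+\gamma)/\sin\gamma$, ${\sf b}=\sin u/\sin\gamma$, ${\sf c}=1$
and ${\sf d}=0$. For $\Delta=\pm1$ one takes the limits ${\sf a}=1+u$,
${\sf b}=\pm u$. The determinant is not identically zero in any of these
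cases, so every $\Delta$ is covered.

\subsubsection{Hubbard chain}

Shastry's $R$ matrix \cite{shastry,shwa} is regular and solves (\ref{ybe}),
although it is not a function of $u-v$. Up to invertible one-site factors,
$R(u,0)$ is the tensor product of two six-vertex matrices with
$\gamma=\pi/2$. Such factors do not affect the invertibility of the partial
transpose, so property (iii) holds. The theorem applies to all operators
which are local after the Jordan--Wigner transformation, in particular to the
densities and currents of charge and spin.

\subsection{Lanczos coefficients}

We now work on the infinite chain at infinite temperature. The scalar product
is $\langle X,Y\rangle=\tr(X^*Y)$, with the trace normalised by $\tr1=1$, and
$\|\cdot\|_2$ is the associated norm. Let $h$ and $O$ be Hermitian, with
$\|O\|_2=1$. The spectral measure $\mu$ of $O$ is an even probability
measure, with moments $m_{2n}=\|\delta^nO\|_2^2$.

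Orthonormalising $O,\delta O,\delta^2O,\dots$ produces operators $O_n$ and
the Lanczos coefficients $b_n$, with
$\delta O_n=b_{n+1}O_{n+1}+b_nO_{n-1}$. One has
\begin{equation}\label{monic}
b_1^2\cdots b_n^2=\min_q\|q(\delta)O\|_2^2=\min_q\int|q|^2d\mu,
\end{equation}
where $q$ runs over the monic polynomials of degree $n$. The Krylov
complexity is ${\cal K}(s)=\sum_nn\,|\phi_n(s)|^2$, where
$\phi_n(s)=\langle O_n,e^{is\delta}O\rangle$.

\begin{theorem}\label{th:lanczos}
Consider either the XXZ chain (\ref{xxz}) with any real $\Delta$ and
$O=\sigma^x_0$, or the $gl(N)$ chain $h=\cP$ with $O$ proportional to
$E_{12}+E_{21}$ on the site $0$. There are constants $c,C>0$ such that, for
all $n\ge1$,
\begin{equation}\label{lanczos}
(cn)^n\le b_1^2\cdots b_n^2\le m_{2n}\le(Cn)^n
\qquad\mbox{and}\qquad b_n\le C\sqrt n.
\end{equation}
Moreover ${\cal K}(s)\le C^2s^2$ for all $s$, and
$e^{-CW^2}\le\mu\{|\omega|\ge W\}\le e^{-cW^2}$ for large $W$.
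\end{theorem}
For the Heisenberg chain, rotation invariance extends the statement to every
component of the spin.\\[2mm]
\textbf{Proof:} Theorem \ref{th:closed} gives $m_{2n}\le(an)^n$ for some
constant $a$, and (\ref{monic}) gives $b_1^2\cdots b_n^2\le m_{2n}$.

\emph{Lower bound.} Take first the XXZ chain. Grade the local operators by
the eigenvalues of $[\sum_xx\,\sigma^+_x\sigma^-_x,\,\cdot\,]$. Components of
different degrees are orthogonal, and $\sigma^x_0$ has degree $0$. We have
$\delta=\delta_++\delta_0+\delta_-$, where
$$
\delta_+=\Big[\sum_x\sigma^+_{x+1}\sigma^-_x,\,\cdot\,\Big]
$$
raises the degree by one, its adjoint $\delta_-$ lowers it by one, and
$\delta_0$ preserves it. Only $\delta_0$ depends on $\Delta$. If $q$ is monic
of degree $n$, the component of degree $n$ of $q(\delta)O$ is $\delta_+^nO$.

The norm of this component can be computed at $\Delta=0$. The derivations
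$\delta_+$ and $\delta_-$ commute, because the commutator of their generators
is a telescopic sum. Hence
$$
\langle O,(\delta_++\delta_-)^{2n}O\rangle=\binom{2n}{n}\|\delta_+^nO\|_2^2.
$$
The exact result of \cite{brja,cape} is
$\langle O,e^{is(\delta_++\delta_-)}O\rangle=e^{-s^2}$, so the left hand side
equals $(2n)!/n!$. Thus $\|\delta_+^nO\|_2^2=n!$, and
$\|q(\delta)O\|_2^2\ge n!$ for every $\Delta$.

For the $gl(N)$ chain, $q(\delta)O$ acts on at most $2n+1$ sites. It
preserves the subspace where only the colours $1$ and $2$ occur, and there it
restricts to the corresponding operator of the Heisenberg chain. Taking the
normalisations into account, we get in both cases
\begin{equation}\label{lower}
\int|q|^2d\mu\ge c_2^n\,n!\qquad\mbox{for $q$ monic of degree $n$},
\end{equation}
with $c_2=(2/N)^2\le1$, and $N=2$ for XXZ. By (\ref{monic}), this proves the
first inequality in (\ref{lanczos}).

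\emph{Pointwise bound.} We use a restricted range argument, of the kind
familiar for polynomials orthogonal with respect to exponential weights. Fix
$n$ and use the variable $y=\omega/\sqrt n$. Put $g=c_2/e$. Since
$k!/n^k\ge e^{-n}$, inequality (\ref{lower}) shows that every monic
polynomial in $y$ of degree $k\le n$ has squared norm at least $g^n$.

Choose $B\ge1$ with $(6a/B)^2\le g/8$. From
$\int y^{4n}d\mu\le(2a)^{2n}$ we get
\begin{equation}\label{outside}
\int_{|y|>B}(3|y|)^{2n}d\mu\le(6a/B)^{2n}\le(g/8)^n.
\end{equation}
Let $q(y)$ be a non-zero polynomial of degree less than $n$. After
multiplication by a constant, $q=q_1q_2$, where $q_1$ is monic and carries
the zeros of modulus at most $2B$, while $q_2(0)=1$ and $q_2$ carries the
other zeros.

For $|y|>B$, each linear factor of $q_1$ or $q_2$ is bounded by $3|y|$. Hence
$|q_1|^2$ and $y^2|q|^2$ are both at most $(3|y|)^{2n}$ there. By
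(\ref{outside}), it follows that $\int_{|y|\le B}|q_1|^2d\mu\ge g^n/2$. For
$|y|\le B$ we have $|q_2|\ge2^{-n}$. Therefore
$$
\int|q|^2d\mu\ge\tfrac12(g/4)^n\ge(g/8)^n\ge\int_{|y|>B}y^2|q|^2d\mu,
$$
and so $\int y^2|q|^2d\mu\le(B^2+1)\int|q|^2d\mu$. Applied to the orthonormal
polynomial of degree $n-1$, this gives
$b_n^2\le\|\delta O_{n-1}\|_2^2\le(B^2+1)\,n$.

\emph{Krylov complexity.} Let ${\cal K}_M=\sum_n\min(n,M)|\phi_n|^2$. The
three-term recursion and the Cauchy--Schwarz inequality give
$$
|{\cal K}_M'|\le2\sum_{n=1}^Mb_n|\phi_n||\phi_{n-1}|\le2C\sqrt{{\cal K}_M}.
$$
Since ${\cal K}_M(0)=0$, we get ${\cal K}_M(s)\le C^2s^2$, and we let
$M\to\infty$.

\emph{Tails.} The upper bound is corollary \ref{cor:tail}. For the lower
bound, the Paley--Zygmund inequality gives
$$
\mu\{\omega^{2n}\ge m_{2n}/2\}\ge\frac{m_{2n}^2}{4m_{4n}}
\ge\frac14\Big(\frac{c}{2a}\Big)^{2n}.
$$
On this set $\omega^2\ge cn/2$. It suffices to take
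$n=\lceil2W^2/c\rceil$ and to adjust the constants.
\finproof

\section{Open spin chains with integrable boundaries\label{sect:open}}

\subsection{Reflection matrices and transfer matrix}

Let $R(u,v)=R(u-v)$ be admissible. Let $K^\pm(u)\in\End(V)$ be holomorphic
near $0$, with $K^-(0)=1$ and $\tr K^+(0)=1$. We consider the double row
transfer matrix
\begin{equation}\label{double}
{\sf t}(u)=\tr_a\Big(K^+_a(u)\,T_a(u)\,K^-_a(u)\,\bT_a(-u)\Big).
\end{equation}
The boundaries are called \emph{integrable} if $[{\sf t}(u),{\sf t}(v)]=0$
for every $L$. In Sklyanin's construction \cite{sklyanin}, this follows from
the reflection equation for $K^-$ and its dual for $K^+$. No other property
of $K^\pm$ will be needed.

Regularity gives ${\sf t}(0)=1$ and ${\sf t}'(0)=2H_{\rm open}$, where
\begin{equation}
H_{\rm open}=\sum_{x=1}^{L-1}h_{x,x+1}+\tfrac12(K^-)'(0)_1
+\tr_a\big(K_a^+(0)\,h_{La}\big)+\tfrac12\tr(K^+)'(0).
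\end{equation}

\subsection{Growth of local operators}

\begin{theorem}\label{th:open}
For integrable boundaries, the bounds (\ref{main1}) and (\ref{main2}) hold
with $H$ replaced by $H_{\rm open}$. The constant depends on $R$ and $K^\pm$,
but not on $L$ or on the position of $O$. If $H_{\rm open}$ is Hermitian,
corollary \ref{cor:tail} holds as well.
\end{theorem}
\textbf{Proof:} Decrease $r_0$ so that $K^\pm$ are holomorphic near
$|u|\le r_0$. We check that the pair ${\sf t}(u)$ and
$\bar{\sf t}(u):={\sf t}(-u)$ has the properties used for $t(u)$ and
$\bt(u)$. These operators commute by hypothesis, and both equal $1$ at $u=0$.

To prove (\ref{sandwich}), cut the chain into the $p$ sites carrying $O$ and
the two segments to their left and right. Expand the matrix products in
$$
{\sf t}(u_1)\cdots{\sf t}(u_K)\,O\,{\sf t}(-u_1)\cdots{\sf t}(-u_K).
$$
Each transfer matrix contains three pieces of $T$, three pieces of $\bT$ and
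two reflection matrices. We thus get $d^{16K}$ terms. In each term, the
entries of $K^\pm$ contribute a number of modulus at most $c_3^K$, and the
middle factor has norm at most $c_1^{4pK}\|O\|$.

On each outer segment, ${\sf t}(u_j)$ supplies one entry of $T(u_j)$ and one
of $\bT(-u_j)$, while ${\sf t}(-u_j)$ supplies one entry of $T(-u_j)$ and one
of $\bT(u_j)$. The factor on that segment is therefore a balanced monomial of
order $2K$, with arguments $\pm u_1,\dots,\pm u_K$. Proposition
\ref{prop:bal} allows any order of the letters, and (\ref{sandwich}) follows.

In ${\sf t}(-u){\sf t}'(u)$, the derivative acts on one of the two reflection
matrices or on one of the $2L$ factors $R^{\pm1}$. In the first case we get
balanced monomials of order $2$ on the whole chain. In the second case we get
such monomials on both sides of the site concerned. This proves
(\ref{deriv}).

Proposition \ref{prop:inv} now holds with the same proof and with
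$\Lambda_1=2H_{\rm open}$. The $n$-fold commutator of $H_{\rm open}$ with $O$
is unchanged if we delete the sites at distance more than $n+1$ from the
support and move the boundary terms to the new ends. We may thus again assume
$L\le p+2n+2$. The rest of the proof of theorem \ref{th:closed}, and that of
corollary \ref{cor:tail}, apply without change.
\finproof

\subsection{Examples}

Take the fundamental $gl(N)$ matrix $R(u)=\cP+u$, together with
$$
K^-(u)=1+\xi u\,\mathrm{diag}(1,\dots,1,-1,\dots,-1),\qquad K^+(u)=1/N.
$$
These are diagonal boundaries of the family studied in \cite{acdfr}. The
theorem applies for every $\xi$, and $\xi=0$ gives the chain with free ends.

For $N=2$, one may take $K^-(u)=1+uB_-$ and
$K^+(u)=\frac12\big(1+(u+1)B_+\big)$, with arbitrary traceless matrices
$B_\pm$. This gives the Heisenberg chain with two arbitrary boundary fields,
which need not be parallel. Since no eigenvector enters the proof,
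non-diagonal boundaries cause no additional difficulty.

\subsection*{Perspectives}

Theorem \ref{th:lanczos} bounds $b_n/\sqrt n$ from above for every $n$, but
from below only in geometric mean. We have not proved that this ratio
converges, and our constants are far from optimal. It would be interesting to
compute the exact Gaussian rate as a function of $\Delta$. We also do not
know whether the non-degeneracy condition (iii) can be removed.

\end{document}
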